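\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{ntt}[thm]{}
\newtheorem{rem}[thm]{Remark}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\g}{\mathfrak{g}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ad}{ad}

\title{Zero-cycles on cominuscule schemes\\ over semilocal rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Springer's theorem for cominuscule flag schemes, among them quadrics, maximal isotropic Grassmannians and the forms of $\E_6/P_1$ and $\E_7/P_7$, over every semilocal ring. The finite extension need not be \'etale, monogenic, or even flat. As an application, a rationally isotropic quadratic space over any regular local ring containing $1/2$ is isotropic.
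\end{abstract}

\section{Introduction}

Let $R$ be a semilocal ring, $G$ a simple group scheme over $R$, and $X$ the scheme of its parabolic subgroups of a given type. Suppose that $X$ has a point in a finite $R$-algebra of degree prime to $p$. We ask whether $X(R)\ne\emptyset$. Over a field this is the question whether $\deg\CH_0(X)\subset p\zz$ for anisotropic $X$.

Gille and Semenov \cite[Theorem~2.10]{GS10} deduced a criterion for this inclusion from the norm principle \cite{Gi97}, \cite{Me96}. They work with simply laced groups over perfect fields of characteristic $\ne2,3$, and apply the criterion to quadrics, maximal orthogonal Grassmannians, $\E_6/P_1$ and $\E_7/P_7$. All these varieties are cominuscule. Some restriction on $X$ is needed, by Parimala's example \cite{Par05}.

Over rings, the known results concern classical groups and special extensions. Springer's theorem was studied by Panin and Rehmann \cite{PR07}, Panin and Pimenov \cite{PP10}, and Scully \cite{Sc18}. Gille and Neher proved it for \'etale and for monogenic extensions of any semilocal ring \cite{GN21}, and for monogenic extensions of LG rings \cite{GN26}. For hermitian forms and \'etale extensions see \cite{BFP22}.

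One reason to work over rings is a conjecture of Colliot-Th\'el\`ene and Panin (see \cite{Ce22}): if $R$ is regular local with fraction field $F$, then $X(F)\ne\emptyset$ implies $X(R)\ne\emptyset$. For quadrics it goes back to \cite{CT79}, and it implies the Grothendieck--Serre conjecture for orthogonal groups. That case is known when $R$ contains a field of characteristic $\ne2$ \cite{Pa09}, \cite{PP10}, \cite{Sc18}; Panin and Pimenov have also studied unramified rings of mixed characteristic. For ramified $R$ even the injectivity of $W(R)\to W(F)$ was, to our knowledge, known in general only in dimension $\le4$ \cite{BW02}. Panin and Petrov \cite{PPe15} treat most exceptional types, but not $\E_7/P_7$, over rings containing an infinite field.

In this paper we answer the first question for all cominuscule $X$ whose coweight has $p$-power order, over all semilocal rings (Theorem~\ref{main}). The only hypothesis on the finite algebra is that each of its fibres has a point of degree prime to $p$. This is new already for quadrics. We then prove the conjecture of Colliot-Th\'el\`ene and Panin for these $X$ over every regular local ring $(R,\mathfrak m)$, except when $0\ne p\in\mathfrak m^2$ (Corollary~\ref{regular}). We do not settle that last case. For quadrics $p=2$, so all regular local rings containing $1/2$ are covered, ramified or not.

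We replace the norm principle by the construction of a $G$-torsor on $\pp^1_R$ whose Harder--Narasimhan reduction is the desired parabolic subgroup. Modifying torsors on $\pp^1$ by unipotent loops is a technique of Fedorov and Panin \cite{FP15}. The plan of combining a Springer theorem with a moving lemma is due to Panin \cite{Pa09}. Our moving lemma uses linkage, as in Hironaka's smoothing of cycles \cite{Hi68}, and Chow's projecting cones \cite[\S11.4]{Fu98}.

\section{Torsors on the line and the main theorem}

\begin{ntt}[Cominuscule schemes]\label{setup}
Let $G_0$ be a split adjoint simple group and $\alpha_i$ a simple root with coefficient $1$ in the highest root (Bourbaki numbering). Let $P_i$ and $\omega$ be the corresponding maximal parabolic subgroup and fundamental coweight. We assume that the order of $\omega$ modulo the coroot lattice is a power of a prime $p$. The possibilities are as follows.
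\begin{center}
\begin{tabular}{l|l|l}
type & $G_0/P_i$ & $p$\\ \hline
$\mathrm A_{n-1}$ & Grassmannian of $i$-planes & $n/\gcd(n,i)$ is a power of $p$\\
$\mathrm B_n$, $\mathrm D_n$ & quadric & $2$\\
$\mathrm C_n$, $\mathrm D_n$ & maximal isotropic Grassmannian & $2$\\
$\E_6$ & $\E_6/P_1$, $\E_6/P_6$ & $3$\\
$\E_7$ & $\E_7/P_7$ & $2$
\end{tabular}
\end{center}
Let $(G,X)$ be a twisted form of the pair $(G_0,G_0/P_i)$ over a ring $R$, for the \'etale topology. Outer forms are allowed. We call $X$ a {\it cominuscule scheme with prime $p$}.
\end{ntt}

\begin{ntt}[Cocharacters]\label{cochar}
We use the following facts from \cite[Exp.~XXVI, \S\S1--3 and 5.2]{SGA3}. Let $C$ be the scheme of pairs consisting of a parabolic subgroup in $X$ and a Levi subgroup of it. Equivalently, $C$ is the scheme of cocharacters $\lambda$ of $G$ of type $\omega$. It is smooth and affine, and $C(A)\to X(A)$ is onto for every $R$-algebra $A$.

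A cocharacter $\lambda\in C(A)$ defines a grading $\g_A=\g_{-1}\oplus\g_0\oplus\g_1$ of the Lie algebra and two opposite parabolic subgroups $P(\lambda^{\pm1})$. Their unipotent radicals $U^\pm$ are the vector groups $\g_{\pm1}$. For an $A$-algebra $B$ let $E_\lambda(B)$ be the group generated by $U^+(B)$ and $U^-(B)$. It is normalized by $\lambda(B^\times)$.

If $A$ is semilocal, then $\g_{\pm1}$ are free and $E_\lambda(A)$ acts transitively on $C(A)$. So for semilocal $A$ we have:
\begin{enumerate}
\item[(a)] if $C(A)\ne\emptyset$, then $C(A)\to C(A/I)$ is onto for every ideal $I$;
\item[(b)] for an $A$-algebra $B$ and $t\in B^\times$, the coset $E_\lambda(B)\lambda(t)$ does not depend on $\lambda\in C(A)$.
\end{enumerate}
\end{ntt}

\begin{ntt}[$p$-covers]
A finite $R$-algebra $S$ is a {\it $p$-cover} if over every prime $\mathfrak p$ of $R$ there is a prime $\mathfrak q$ of $S$ with $[k(\mathfrak q):k(\mathfrak p)]$ prime to $p$. An algebra of dimension prime to $p$ over a field has a residue field of degree prime to $p$. Hence $p$-covers are stable under base change, and every finite locally free algebra of rank prime to $p$ is a $p$-cover.
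\end{ntt}

\begin{ntt}[Gluing]
Until Theorem~\ref{main} the ring $R$ is Noetherian and semilocal. Let $h\in R[z]$ be monic of degree $d$ prime to $p$. Fix $m\ge1$ such that $(md-1)\omega$ lies in the coroot lattice. For an $R$-algebra $A$ put
$$\cO_A=\varprojlim A[z]/(h^j),\qquad \cK_A=\cO_A[1/h].$$
Let $\Gr(A)$ be the set of isomorphism classes of $G$-torsors on $\pp^1_A$ equipped with a trivialization outside $h=0$. All these torsors are trivial along $z=\infty$.

The functor $\Gr$ is an increasing union of projective $R$-schemes. Beauville--Laszlo gluing attaches to $g\in G(\cK_A)$, functorially in $A$, a point $[g]\in\Gr(A)$ depending only on $gG(\cO_A)$. For both facts see \cite[\S3.1]{HR20}. We write $\cE_g$ for the underlying torsor. Our convention is that, for $\mathbb G_m$, the element $h^{-1}$ gives the line bundle $\cO(d)$.
\end{ntt}

\begin{ntt}[Parametrization]\label{param}
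Let $\lambda\in C(\cO_A)$, and suppose that $\g_{\pm1}$ are free, with chosen bases. Given $s$ and $M$, consider the sequences $u_1,\dots,u_s$, taken alternately in $U^+$ and $U^-$, whose coordinates have the form $a(z)/h^M$ with $\deg a<2Md$. They form an affine space $\mathbb A$ over $A$, and we get a morphism
$$\varphi\colon\mathbb A\to\Gr,\qquad (u_j)\mapsto[u_1\cdots u_s\lambda(h^{-m})].$$

Let $B$ be an $A$-algebra and $g\in E_\lambda(\cK_B)\lambda(h^{-m})$. Then $[g]\in\varphi(\mathbb A(B))$ for suitable $s$ and $M$. Indeed, write $g=u_1\cdots u_s\lambda(h^{-m})$ and $t_j=u_{j+1}\cdots u_s\lambda(h^{-m})$. Take $M$ larger than all pole orders, and so large that $t_j^{-1}xt_j\in G(\cO_B)$ for all $j$ and all $x\in G(\cO_B)$ with $x\equiv1\bmod h^M$. Truncating $u_1,u_2,\dots$ modulo $h^M$, in this order, does not change $gG(\cO_B)$.
\end{ntt}

We say that a $G$-torsor on $\pp^1_T$ is {\it balanced} at a point of $T$ if its geometric fibre there is isomorphic to $\omega_*\cO(1)$.

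\begin{lem}\label{rigid}
Let $T$ be a Noetherian $R$-scheme and $\cE$ a $G$-torsor on $\pp^1_T$, trivial along $\infty$. The set of points at which $\cE$ is balanced is open. If it is all of $T$, then $X(T)\ne\emptyset$.
\end{lem}
\begin{proof}
\'Etale locally on $T$ choose $\lambda\in C$. The isomorphisms $\lambda_*\cO(1)\to\cE$ form an affine scheme of finite type over the base. It is smooth, because
$$\ad\lambda_*\cO(1)=\g_1(1)\oplus\g_0\oplus\g_{-1}(-1)$$
has no $H^1$. Its image is the balanced locus, which is therefore open.

Over this locus $\cE\simeq\lambda_*\cO(1)$ \'etale locally on $T$, and $P(\lambda)$ defines a section of $\cE\times^GX$. The corresponding parabolic subgroup of $\mathrm{Aut}(\cE)$ is the stabilizer of the flag $\g_1(1)\subset\g_1(1)\oplus\g_0$ in $\ad\cE$. This flag is intrinsic: its terms are generated by the global sections of $(\ad\cE)(-1)$ and of $\ad\cE$. So the local sections descend to $\pp^1_T$. Now restrict to $\infty$.
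\end{proof}

\begin{lem}\label{loop}
For every $\lambda\in C(\cO_R)$ there is $g\in E_\lambda(\cK_R)\lambda(h^{-m})$ such that $\cE_g$ is balanced at all points of $\Spec R$.
\end{lem}
\begin{proof}
By openness it is enough to treat the closed points. If $k_j$ are their residue fields, then $\cK_R\to\prod\cK_{k_j}$ is onto, and hence so is $E_\lambda(\cK_R)\to\prod E_\lambda(\cK_{k_j})$. Thus we may assume that $R=k$ is a field.

Suppose first that $k$ is finite or algebraically closed. Then $G$ is quasi-split, so $C(k)\ne\emptyset$. By \ref{cochar}(b) for the semilocal ring $\cO_k$ we may assume $\lambda\in C(k)$. Put $t=1/z$. The group $E_\lambda(k((t)))$ is the image of the group of $k((t))$-points of the simply connected cover of $G$. This follows from \cite[Proposition~6.2]{BT73} and the quasi-split case of the Kneser--Tits problem (see \cite{Gi09}). By the choice of $m$, it contains $\lambda(t^{md-1})$. The ring $k[z,1/h]$ is dense in $k((t))$, so there is $\gamma\in E_\lambda(k[z,1/h])$ with
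$$\gamma\,\lambda(t^{md-1})\in G(k[[t]]).$$
Extend the trivial torsor on $\Spec k[z,1/h]$ by gluing with $\lambda(h^{-m})$ along $h=0$ and with $\lambda(t^{md-1})$ at $\infty$. The result is $\lambda_*\cO(1)$. Changing the trivialization by $\gamma$ identifies it with $\cE_g$ for $g=\gamma\lambda(h^{-m})$.

Now let $k$ be any infinite field. By the case of $\bar k$ and by \ref{param}, the balanced locus of a suitable $\varphi\colon\mathbb A\to\Gr$ is a non-empty open subset of an affine space over $k$. It has a rational point.
\end{proof}

\begin{lem}\label{mono}
If $X(R[z]/(h))\ne\emptyset$, then $X(R)\ne\emptyset$.
\end{lem}
\begin{proof}
A point of $C(R[z]/(h))$ lifts to $C(\cO_R)$ by smoothness. Apply Lemmas~\ref{loop} and~\ref{rigid}.
\end{proof}

\begin{thm}\label{main}
Let $R$ be any semilocal ring, $X$ a cominuscule $R$-scheme with prime $p$, and $S$ a $p$-cover of $R$. If $X(S)\ne\emptyset$, then $X(R)\ne\emptyset$.

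In particular, this holds for every finite locally free $R$-algebra $S$ of rank prime to $p$.
\end{thm}
\begin{proof}
{\it Step 1: we may assume that $R$ is essentially of finite type over $\zz$.}
The given point lifts to a finite, finitely presented algebra which surjects onto $S$, and this algebra is again a $p$-cover. So we may assume that $G$, $X$, $S$ and the point are defined over all sufficiently large finitely generated subrings $R_\alpha\subset R$.

Let $B_\alpha\subset\Spec R_\alpha$ be the set of primes at which the $p$-cover condition fails. By generic freeness its complement is a union of constructible sets. Hence $B_\alpha$ is compact in the constructible topology. The $B_\alpha$ form an inverse system. Its limit is empty, since a quotient of $S\otimes k(\mathfrak p)$ of degree prime to $p$ is defined over some $k(\mathfrak p\cap R_\alpha)$. So some $B_\alpha$ is empty. Replace $R$ by the semilocalization of this $R_\alpha$ at the primes lying under the maximal ideals of $R$.

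We now argue by induction on $\dim R$.

{\it Step 2: we may assume that $R$ is a normal domain.}
By smoothness we may assume $R$ reduced. Its normalization $R'$ is finite over $R$ and is a product of normal semilocal domains. Suppose that $C(R')\ne\emptyset$, and let $I$ be the conductor. Either $R/I=0$ or $\dim R/I<\dim R$, so $C(R/I)$ has a point. By \ref{cochar}(a) its image in $C(R'/I)$ lifts to $C(R')$. Since $R=R'\times_{R'/I}R/I$ and $C$ is affine, we get $C(R)\ne\emptyset$.

So let $R$ be a normal domain with fraction field $F$. By induction,
\begin{equation}\label{ind}
C(R/fR)\ne\emptyset\quad\text{for all }f\ne0.
\end{equation}
From here on we use the $p$-cover condition only at the generic point. Passing to a quotient of $S$, we assume that $S\supset R$ is a domain whose fraction field $K$ has degree prime to $p$ over $F$.

{\it Step 3: we may assume that $K/F$ is separable.}
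Otherwise $F$ has positive characteristic different from $p$. Take a power $q$ of it such that $FK^q/F$ is separable. Let $s_1,\dots,s_r$ generate $S$ over $R$, and put
$$S'=R[s_1^q,\dots,s_r^q],\qquad T=S'[t_1,\dots,t_r]/(t_1^q-s_1^q,\dots,t_r^q-s_r^q).$$
The surjection $T\to S$ has nilpotent kernel, because $T^q\subset S'$. Hence $X(T)\ne\emptyset$. Applying Lemma~\ref{mono} $r$ times gives $X(S')\ne\emptyset$. Replace $S$ by $S'$.

{\it Step 4: construction of a balanced torsor.}
Choose $\theta\in S$ with $K=F(\theta)$. Since $R$ is normal, the minimal polynomial $h$ of $\theta$ lies in $R[z]$. If $R$ is a field, Lemma~\ref{mono} finishes the proof. Otherwise choose $f\ne0$ in the Jacobson radical of $R$ such that $S[1/f]=R[1/f][z]/(h)$ and this algebra is \'etale over $R[1/f]$. Let $\hat R$ be the $f$-adic completion of $R$. It is semilocal and faithfully flat over $R$. Put
$$A=R[1/f],\qquad \hat A=\hat R[1/f],\qquad \hat S=S\otimes_R\hat R.$$
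Then $A$ is $f$-adically dense in $\hat A$, and $A\cap\hat R=R$.

Choose $\lambda\in C(S)$. By \eqref{ind} and smoothness there is also $\lambda_0\in C(\hat R)$. Lemma~\ref{loop} over $\hat R$ gives $g_0\in E_{\lambda_0}(\cK_{\hat R})\lambda_0(h^{-m})$ such that the point $y_0=[g_0]\in\Gr(\hat R)$ is balanced.

\begin{claim}
There is $y\in\Gr(R)$ which agrees with $y_0$ modulo $f$.
\end{claim}

By \'etaleness the map $\cO_A\to A[z]/(h)=S[1/f]$ has a unique $A$-algebra section. Thus $\cO_A$ is an $S$-algebra and, compatibly, $\cO_{\hat A}$ is an $\hat S$-algebra. In particular we may view $\lambda$ in $C(\cO_A)$. The ring $\hat S$ is semilocal, and both $\lambda$ and $\lambda_0$ lie in $C(\hat S)$. So \ref{cochar}(b) gives
$$g_0\in E_\lambda(\cK_{\hat A})\,\lambda(h^{-m}).$$
By \ref{param} there are a morphism $\varphi\colon\mathbb A\to\Gr$, {\it defined over $A$}, and a point $v\in\mathbb A(\hat A)$ with $\varphi(v)=y_0$ over $\hat A$.

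Both $\varphi$ and $y_0$ factor through a projective $R$-subscheme of $\Gr$. As $\hat R$ is semilocal, $y_0$ factors through an affine open subset $W$ of it. Let $c_j$ be finitely many generators of the $R$-algebra $R[W]$. The open set $\varphi^{-1}(W)_{\hat A}$ contains the section $v$. Hence it contains the principal open set defined by some polynomial $a$ over $\hat A$ with $a(v)=1$. On this set $\varphi^*c_j=b_j/a^e$ for some polynomials $b_j$, and $b_j(v)=c_j(y_0)\in\hat R$. Take $v'\in\mathbb A(A)$ so close to $v$ that
$$a(v')\in1+f\hat R,\qquad b_j(v')\in b_j(v)+f\hat R.$$
Then $y=\varphi(v')$ lies in $W$ over $\hat A$, hence over $A$ by faithful flatness. Its coordinates $c_j(y)$ lie in $A\cap\hat R=R$ and are congruent to $c_j(y_0)$ modulo $f$. This proves the Claim.

The torsor $y$ is balanced at the closed points of $\Spec R$, hence everywhere. By Lemma~\ref{rigid} we have $X(R)\ne\emptyset$.
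\end{proof}

\begin{rem}
Over an arbitrary field the theorem says that $\deg\CH_0(X)\subset p\zz$ if $X$ is anisotropic. Over a domain, a condition on the generic degree alone would not suffice. Let $R$ be the local ring of $\mathbb R[x,y]/(x^2+y^2)$ at the origin. Its normalization is finite and birational over $R$, and contains $\mathbb C$. The anisotropic real conic has a point there, but has none over $R$.
\end{rem}

\section{Applications}

A {\it quadratic space} is a quadratic form on a free module whose projective quadric is smooth. It is {\it isotropic} if it vanishes on a unimodular vector.

\begin{cor}[Springer's theorem]\label{springer}
Let $q$ be a quadratic space of rank $\ge3$ over a semilocal ring $R$. Let $S$ be a $2$-cover, for example any finite locally free algebra of odd rank. If $q_S$ is isotropic, then so is $q$.
\end{cor}
\begin{proof}
If the rank is not $4$, the quadric is cominuscule with prime $2$. In rank $4$ it is the Weil restriction of a conic over the discriminant algebra $Z$, and we apply Theorem~\ref{main} to $Z\to S\otimes_RZ$.
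\end{proof}

\begin{cor}[Hyperbolicity]
Let $R$ be a semilocal ring containing $1/2$. Let $(A,\sigma)$ be an Azumaya algebra of degree $2n\ge6$ with an orthogonal, symplectic or unitary involution over $R$. If $\sigma$ becomes hyperbolic over a finite locally free algebra $S$ of odd rank, then it is hyperbolic.
\end{cor}
\begin{proof}
We may assume that $R$ and $S$ are connected. Hyperbolicity means that the scheme $X$ of isotropic right ideals of reduced rank $n$ has a point. In the symplectic and unitary cases $X$ is cominuscule with prime $2$. In the orthogonal case $X$ maps to the spectrum of the discriminant algebra $Z$, so $S$ is a $Z$-algebra. It is projective over $Z$, as $Z$ is \'etale over $R$. If $Z$ were connected, the rank of $S$ over $R$ would be even. Thus $Z$ splits and $X$ is a disjoint union of two cominuscule schemes, one of which has an $S$-point.
\end{proof}

\begin{cor}
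Let $G$ be a simple group scheme of inner type $\E_6$ (resp.\ of type $\E_7$) over a semilocal ring $R$. If $G$ has a parabolic subgroup of type $1$ (resp.\ $7$) over a $3$-cover (resp.\ a $2$-cover), then it has one over $R$.\qed
\end{cor}

To treat regular rings we need a supply of $p$-covers. Homogeneity plays no role in the next lemma.

\begin{lem}[Moving lemma]\label{moving}
Let $R$ be a regular local ring with fraction field $F$. Assume that $p\in R^\times$ or that $R/pR$ is regular. Let $X$ be a smooth projective $R$-scheme with geometrically connected fibres of positive dimension. If $X_F$ has a closed point of degree prime to $p$, then $X$ has a point in a $p$-cover of $R$.
\end{lem}
\begin{proof}
{\it Case 1: $p\in R^\times$.}
Every regular local ring is a filtered colimit of regular local rings essentially of finite type over $\zz$ \cite{Po19}. The closed point spreads out to a point of $X$ in a free $R[1/f]$-algebra of rank prime to $p$, for some $f\ne0$, and these data descend. So we may assume that $R$ is essentially of finite type over $\zz[1/p]$.

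Call a projective $R$-scheme $Y$ with a morphism to $X$ {\it admissible} if $Y\to\Spec R$ is a local complete intersection morphism of virtual relative dimension $0$, and the finite $F$-scheme $Y_F$ has degree prime to $p$.

By Gabber's theorem \cite[Theorems~2.1 and 2.4]{IT14}, an integral separated scheme of finite type over $\zz[1/p]$ has a regular projective alteration of degree prime to $p$. Apply this to a finite type model of the closure of the given point. We obtain an admissible $Y$, since a morphism of finite type between regular schemes is a local complete intersection.

Choose an admissible $Y$ whose closed fibre has the least possible dimension $\delta$, and suppose that $\delta\ge1$. Embed $Y$ over $X$ into $P=X\times\pp^N$. Let $c$ be the relative dimension of $P$ over $R$. The embedding is regular of codimension $c$. Let $B$ be the blow-up of $P$ along $Y$. It is a local complete intersection over $R$ of virtual relative dimension $c$. Its exceptional divisor $D$ is a $\pp^{c-1}$-bundle over $Y$. So the closed fibre of $B$ has dimension at most
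$$\max(c,\ \delta+c-1)=\delta+c-1.$$

Let $H$ be ample on $P$. For a large multiple $n$ of $p$ the class $L=nH-D$ is ample on $B$. On the generic fibre,
$$(L^c)=n^c(H^c)-\deg Y_F,$$
because the multiplicity of a zero-dimensional local complete intersection in a smooth variety equals its length. This number is prime to $p$.

Cut $B$ successively by sections of $a_1L,\dots,a_cL$, with all $a_j$ prime to $p$. At each step we require that the section does not vanish at the associated points of the current scheme, nor at the generic points of its closed fibre. Such sections exist for all large $a_j$: specialize these points to closed ones and use Serre vanishing.

The resulting scheme $Y'$ is regularly embedded in $B$ with codimension $c$. It maps to $X$, and $\deg Y'_F=a_1\cdots a_c(L^c)$. Thus $Y'$ is admissible. Its closed fibre has dimension at most $\delta-1$, a contradiction.

Hence $\delta=0$ and $Y=\Spec S$ is finite over $R$. Locally $Y$ is cut out by $c$ equations in a smooth scheme of relative dimension $c$, and its fibres are finite. So $S$ is flat, and its rank is prime to $p$.

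{\it Case 2: $p\notin R^\times$ and $R/pR$ is regular.}
Put $V=\mathbb F_p$ if $pR=0$, and $V=\zz_{(p)}$ otherwise. By Popescu's theorem \cite{Po86}, $R$ is a filtered colimit of smooth $V$-algebras. So we may assume that $R=\cO_{U,u}$, where $U$ is integral, affine and smooth of relative dimension $r$ over $V$. We may also assume that $X$ extends to a smooth projective $W\to U$ of relative dimension $c$ and, after specializing, that $u$ is closed. Put $T=W_u$ and $n=r+c$. A subscript $0$ denotes reduction modulo $p$.

Consider the integral closed subschemes $Z\subset W$ which are generically finite of degree prime to $p$ over $U$. Choose one with $\delta=\dim(Z\cap T)$ minimal, and suppose that $\delta\ge1$. Embed $W$ into a projective space over $V$ using a line bundle $H$ which is a $p$-th power. Let $\bar W$ and $\bar Z$ be the closures. They are flat over $V$, so $\dim\bar W_0=n$ and $\dim\bar Z_0=r$. If $n+1$ linear forms are general modulo $p$, then:
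\begin{enumerate}
\item[(i)] they define a finite morphism $\pi\colon\bar W\to\pp^n_V$;
\item[(ii)] $\pi$ is \'etale at the generic points of $Z_0$ and of $Z\cap T$;
\item[(iii)] only finitely many $(t,z)\in T\times\bar Z_0$ satisfy $t\ne z$ and $\pi(t)=\pi(z)$.
\end{enumerate}
Here (ii) uses the smoothness of $W$ over $V$. For (iii), note that $\dim(T\times\bar Z_0)=n$, and that identifying two distinct points is a condition of codimension $n$ on the forms. Such forms exist over a finite \'etale extension of $V$ of degree prime to $p$. We make this base change and omit it from the notation. It multiplies degrees over $U$ by a number prime to $p$, and at the end we take images in the original $W$.

The morphism $\pi|_W$ is quasi-finite between smooth $V$-schemes of the same relative dimension, hence flat. The scheme $\tilde Z=W\times_{\pp^n}\bar Z$ is finite over $W$, and its cycle pushes forward to $(\pi|_W)^*\pi_*[\bar Z]$ \cite[Proposition~1.7]{Fu98}. On $X_F$ the latter cycle is rationally equivalent to a multiple of $H^c$. So the degree of $\tilde Z$ over $U$ is divisible by $p$.

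The diagonal copy of $Z$ is open in $\tilde Z$ wherever $\pi$ is \'etale. By (ii) it has multiplicity one. Therefore some other component of $\tilde Z$ has degree prime to $p$ over $U$. Its points above $T$ either lie off the diagonal, or lie above the part of $Z\cap T$ where $\pi$ is not \'etale. By (ii) and (iii) its image in $W$ meets $T$ in dimension less than $\delta$, a contradiction.

Hence $\delta=0$, and $Z_R=\Spec S$ is finite over $R$ with generic degree $e$ prime to $p$. As $R$ is regular, $S$ has a finite free resolution over $R$. Thus for every prime $\mathfrak p$ of $R$
$$e=\sum_j(-1)^j\dim_{k(\mathfrak p)}\mathrm{Tor}_j^R(S,k(\mathfrak p)).$$
Each Tor is a module over $S\otimes k(\mathfrak p)$, so its dimension is a sum of residue degrees. One of these degrees is prime to $p$, and $S$ is a $p$-cover.
\end{proof}

\begin{cor}\label{regular}
Let $R$ be a regular local ring with fraction field $F$, and $X$ a cominuscule $R$-scheme with prime $p$. Assume that $p\in R^\times$ or that $R/pR$ is regular. If $X(R)=\emptyset$, then
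$$\deg\CH_0(X_F)\subset p\zz.$$
In particular, $X(F)\ne\emptyset$ implies $X(R)\ne\emptyset$.
\end{cor}
\begin{proof}
Combine Lemma~\ref{moving} and Theorem~\ref{main}.
\end{proof}

\begin{cor}[Colliot-Th\'el\`ene's question]
Let $R$ be a regular local ring with fraction field $F$, such that $2\in R^\times$ or $R/2R$ is regular. Then a quadratic space over $R$ which is isotropic over $F$ is isotropic over $R$.

If $2\in R^\times$, then $W(R)\to W(F)$ is injective, and quadratic spaces which are isometric over $F$ are isometric over $R$.
\end{cor}
\begin{proof}
In rank $\ge3$ use Lemma~\ref{moving} and Corollary~\ref{springer}. In rank $2$ the quadric is finite over the normal ring $R$, so an $F$-point extends. For the second part, split off hyperbolic planes one at a time and use Witt cancellation over $F$ and over $R$.
\end{proof}

\begin{cor}
Let $H$ be a split reductive group without factors of type $\mathrm G_2$, $\mathrm F_4$ or $\E_8$. An $H$-torsor $\mathcal T$ over a semilocal ring $R$ is trivial in each of the following cases:
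\begin{enumerate}
\item $\mathcal T$ becomes trivial over finite free $R$-algebras whose ranks have greatest common divisor $1$;
\item $R$ is regular local, $6\in R^\times$, and $\mathcal T$ is generically trivial.
\end{enumerate}
\end{cor}
\begin{proof}
Let $Q$ be a minimal standard parabolic subgroup to which $\mathcal T$ has a reduction $\mathcal T_Q$. If $Q$ is the Borel subgroup, then $\mathcal T_Q$ is trivial. Otherwise choose a simple factor of the Levi subgroup of $Q$. It has a vertex as in \ref{setup}. This vertex defines a smaller parabolic subgroup $Q'\subset Q$ and a cominuscule scheme $X=\mathcal T_Q/Q'$.

The map $H(A)\to(H/Q)(A)$ is onto for semilocal $A$. So $\mathcal T_Q$ is trivial, and $X$ has a point, over every semilocal $R$-algebra which trivializes $\mathcal T$.

In case 1, Theorem~\ref{main} gives $X(R)\ne\emptyset$. In case 2 the same follows from Corollary~\ref{regular} if $p\le3$. If $p>3$, the factor has type $\mathrm A$ and corresponds to a generically split Azumaya algebra, which is split by \cite[Theorem~7.2]{AG60}. In all cases $\mathcal T$ reduces to $Q'$, contrary to the choice of $Q$.
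\end{proof}

\begin{rem}
Corollary~\ref{regular} excludes exactly the regular local rings $(R,\mathfrak m)$ with $0\ne p\in\mathfrak m^2$. Theorem~\ref{main} holds for them, and only Lemma~\ref{moving} is missing. Case~1 of its proof uses $p\in R^\times$ only to apply Gabber's theorem. So regular projective alterations of degree prime to $p$ in residue characteristic $p$ would remove the exception.
\end{rem}

\begin{thebibliography}{SGA3}
\small
\bibitem[AG60]{AG60} M.~Auslander, O.~Goldman, The Brauer group of a commutative ring, {\it Trans. Amer. Math. Soc.} 97 (1960).
\bibitem[BW02]{BW02} P.~Balmer, C.~Walter, A Gersten--Witt spectral sequence for regular schemes, {\it Ann. Sci. \'Ecole Norm. Sup.} 35 (2002).
\bibitem[BFP22]{BFP22} E.~Bayer-Fluckiger, U.~First, R.~Parimala, On the Grothendieck--Serre conjecture for classical groups, {\it J. London Math. Soc.} 106 (2022).
\bibitem[BT73]{BT73} A.~Borel, J.~Tits, Homomorphismes ``abstraits'' de groupes alg\'ebriques simples, {\it Ann. of Math.} 97 (1973).
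\bibitem[Ce22]{Ce22} K.~\v Cesnavi\v cius, Problems about torsors over regular rings, {\it Acta Math. Vietnam.} 47 (2022).
\bibitem[CT79]{CT79} J.-L.~Colliot-Th\'el\`ene, Formes quadratiques sur les anneaux semi-locaux r\'eguliers, {\it M\'em. Soc. Math. France} 59 (1979).
\bibitem[FP15]{FP15} R.~Fedorov, I.~Panin, A proof of the Grothendieck--Serre conjecture on principal bundles over regular local rings containing infinite fields, {\it Publ. Math. IH\'ES} 122 (2015).
\bibitem[Fu98]{Fu98} W.~Fulton, {\it Intersection theory}, 2nd ed., Springer, 1998.
\bibitem[Gi97]{Gi97} P.~Gille, La $R$-\'equivalence sur les groupes alg\'ebriques r\'eductifs d\'efinis sur un corps global, {\it Publ. Math. IH\'ES} 86 (1997).
\bibitem[Gi09]{Gi09} P.~Gille, Le probl\`eme de Kneser--Tits, {\it Ast\'erisque} 326 (2009).
\bibitem[GN21]{GN21} P.~Gille, E.~Neher, Springer's odd degree extension theorem for quadratic forms over semilocal rings, {\it Indag. Math.} 32 (2021).
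\bibitem[GN26]{GN26} P.~Gille, E.~Neher, Quadratic spaces and orthogonal groups over semilocal rings, arXiv:2606.30057.
\bibitem[GS10]{GS10} P.~Gille, N.~Semenov, Zero-cycles on projective varieties and the norm principle, {\it Compos. Math.} 146 (2010); arXiv:0801.2114.
\bibitem[HR20]{HR20} T.~Haines, T.~Richarz, The test function conjecture for local models of Weil-restricted groups, {\it Compos. Math.} 156 (2020).
\bibitem[Hi68]{Hi68} H.~Hironaka, Smoothing of algebraic cycles of small dimensions, {\it Amer. J. Math.} 90 (1968).
\bibitem[IT14]{IT14} L.~Illusie, M.~Temkin, Expos\'e X: Gabber's modification theorem (log smooth case), {\it Ast\'erisque} 363--364 (2014).
\bibitem[Me96]{Me96} A.~Merkurjev, A norm principle for algebraic groups, {\it St. Petersburg Math. J.} 7 (1996).
\bibitem[Pa09]{Pa09} I.~Panin, Rationally isotropic quadratic spaces are locally isotropic, {\it Invent. Math.} 176 (2009).
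\bibitem[PPe15]{PPe15} I.~Panin, V.~Petrov, Rationally isotropic exceptional projective homogeneous varieties are locally isotropic, {\it Doc. Math.}, Extra Vol. Merkurjev (2015).
\bibitem[PP10]{PP10} I.~Panin, K.~Pimenov, Rationally isotropic quadratic spaces are locally isotropic: II, {\it Doc. Math.}, Extra Vol. Suslin (2010).
\bibitem[PR07]{PR07} I.~Panin, U.~Rehmann, A variant of a theorem by Springer, {\it Algebra i Analiz} 19 (2007).
\bibitem[Par05]{Par05} R.~Parimala, Homogeneous varieties -- zero-cycles of degree one versus rational points, {\it Asian J. Math.} 9 (2005).
\bibitem[Po86]{Po86} D.~Popescu, General N\'eron desingularization and approximation, {\it Nagoya Math. J.} 104 (1986).
\bibitem[Po19]{Po19} D.~Popescu, On a question of Swan (with an appendix by K.~\v Cesnavi\v cius), {\it Algebr. Geom.} 6 (2019).
\bibitem[Sc18]{Sc18} S.~Scully, The Artin--Springer theorem for quadratic forms over semi-local rings with finite residue fields, {\it Proc. Amer. Math. Soc.} 146 (2018).
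\bibitem[SGA3]{SGA3} M.~Demazure, A.~Grothendieck, {\it Sch\'emas en groupes III}, Lecture Notes in Math. 153, Springer, 1970.
\end{thebibliography}

\end{document}
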